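\documentclass[10pt,fleqn]{article}

\usepackage{mathptmx}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{theo}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{claim}{Claim}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\curv}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
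\newcommand{\co}{\colon\thinspace}

\begin{document}

\title{\textbf{Expansion at every level of the curve complex}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S$ be a closed surface of genus $g$, and let $\fa$ be any finite index subgroup of its mapping class group, congruence or not.
We show that the natural random walk on the $\fa$--orbits of nonseparating curves has second eigenvalue at most $3/g$.
A similar bound holds for punctured surfaces, and so the finite quotients of the complex of nonseparating multicurves are high--dimensional expanders.
It follows that Boggi's vanishing theorem for quotients of the curve complex holds in degrees up to $g/5-1$ with a constant independent of $\fa$.
The proof applies the Hodge index theorem to a two--parameter family of trigonal curves.
\end{abstract}

\section{Introduction}

Let $S=S_{g,n}$ be a Riemann surface of genus $g$ with $n$ punctures, and let $\Gamma=\Gamma(S)$ be the group of mapping classes that fix every puncture.
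Each finite characteristic quotient $G$ of $\pi_1(S)$ gives a homomorphism $\Gamma\to\Out(G)$, and the \textit{congruence subgroups} of $\Gamma$ are those that contain one of the kernels.
Ivanov asked whether $\Gamma$ has any other subgroups of finite index \cite{Ivanov}.
It has none when $g\leq 2$, by work of Diaz, Donagi, and Harbater \cite{DDH}, Asada \cite{Asada}, and Boggi \cite{BoggiOpen,BoggiTopologies}.
In higher genus, Kent showed that the congruence kernel centralizes the braids \cite{Kent}.
Wilton showed that this kernel would vanish if all hyperbolic groups were residually finite \cite{Wilton}, a hypothesis that has since been refuted \cite{OpenAI}.

We do not settle Ivanov's question.
What we prove is an explicit spectral bound, in the spirit of Selberg's bound for congruence subgroups of $\mathrm{SL}_2(\mathbb{Z})$, that holds for all finite index subgroups of $\Gamma$ whatever the answer may be.

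The bound concerns the finite quotients $\curv^\fa=\curv(S)/\fa$ of the curve complex, on which the approach of Boggi \cite{Boggi} and Kent \cite{Kent} to the congruence subgroup problem is built.
The principal fact known about them is Boggi's theorem that the reduced rational homology of $\curv^\fa$ vanishes up to degree $2g-3$ when $n=0$, and up to degree $2g+n-4$ when $g,n\geq 1$.
Putman has recently given a full account of the proof, which uses mixed Hodge theory \cite{Putman}, and there are applications in \cite{PutmanWieland,Holden}.
In spectral terms, Boggi's theorem says that zero is not an eigenvalue of certain Laplacians.
It does not prevent their eigenvalues from tending to zero as the index of $\fa$ grows.

Let $\calN(S)\subset\curv(S)$ be the complex of multicurves whose complement is connected \cite{HarerStability}.
A function on curves, or on tuples of curves, is \textit{periodic} if it is invariant under some finite index subgroup of $\Gamma$.
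Such a function has a mean $\EE$ on each $\Gamma$--orbit, which is its integral against the Haar measure of the profinite completion of $\Gamma$, see Section \ref{Section:Periodic}.
Set
\[
\lambda(S)=\frac{3(2g+n)}{2g^2},
\]
so that $\lambda(S)=3/g$ when $S$ is closed.
We prove the following in Section \ref{Section:Collisions}.

\begin{theo}
Let $g\geq 2$, and let $f$ be a periodic real function of mean zero on the nonseparating curves in $S$.
Then
\[
-\frac{1}{g-1}\,\EE f^2\ \leq\ \EE\, f(\alpha)f(\beta)\ \leq\ \lambda(S)\,\EE f^2,
\]
where $(\alpha,\beta)$ runs over the ordered edges of $\calN(S)$.
\end{theo}

\noindent
In other words, for every finite index $\fa$, the nontrivial eigenvalues of the random walk on the weighted graph underlying $\calN(S)/\fa$ lie between $-1/(g-1)$ and $\lambda(S)$.
We do not know an earlier bound of this kind even for the family of congruence subgroups.

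The link of a simplex with $k$ vertices in $\calN(S_{g,n})$ is $\calN(S_{g-k,\,n+2k})$, and the theorem applies there as well.
When $S$ is closed and $k\leq g/2$, the resulting bound is at most $12/g$.
So, up to half their dimension, the complexes $\calN(S)/\fa$ are \textit{local spectral expanders} in the sense of \cite{DinurKaufman,Oppenheim}, with a parameter that tends to zero with the genus and does not depend on $\fa$.

Garland's method now bounds the higher Laplacians, and in Section \ref{Section:Separating} we carry these bounds over to the whole curve complex.

\begin{theo}
There is a constant $C=C(S)$ with the following property.
Let $\fa$ have finite index in $\Gamma$, and let $0\leq k\leq (2g-n)/10-1$.
Then every $\fa$--invariant real $k$--cocycle $\varphi$ on $\curv(S)$ is the coboundary of an $\fa$--invariant cochain $\psi$ with $\|\psi\|\leq C\|\varphi\|$.
\end{theo}

\noindent
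Here cochains are augmented, and the norm is the $L^2$--norm defined by $\EE$.
Our range of degrees is about a tenth of Boggi's for closed surfaces.
Within it, the theorem makes his result uniform in $\fa$, and reproves it without mixed Hodge theory or the Deligne--Mumford compactification.

Kent asks whether the $\curv^\fa$ are simply connected, and points out that their fundamental groups may even be infinite, see Section 11 of \cite{Kent}.
In Section \ref{Section:Groups} we deduce that these groups have Kazhdan's property (T) whenever $3(2g+n)<(g-1)^2$.
We also show there that a small fraction of all curves suffices to generate a finite index subgroup in the profinite sense.

\begin{cor}
Let $S$ be closed, let $\fa$ have finite index in $\Gamma$, and let $X$ be an $\fa$--invariant set of nonseparating curves of density at least $4/(g-1)$.
Then the subgraph of $\calN(S)$ spanned by $X$ has a component whose stabilizer in $\fa$ is dense in the profinite completion of $\fa$.
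\end{cor}

\noindent
To show that a finite index subgroup contains a congruence subgroup $\kappa$, it is therefore enough to show that it contains one such stabilizer for $\kappa$, and we are free to choose $X$.

\begin{center}
. \quad . \quad .
\end{center}

\noindent
The idea of the proof is to let $S$ vary as a three--sheeted cover of the sphere, with its $2g+4$ branch points moving in a generic projective plane.
Pairs of branch points collide along lines in this plane, and about a third of the collisions pinch a nonseparating curve.
So a periodic function $f$ defines a divisor on a finite branched cover of the plane.
Each line meets about $2g^2$ others at double points, and these record the correlation of $f$ along edges of $\calN(S)$.
It passes through only about $2g$ triple points, and these determine its self--intersection after blowing up.
The Hodge index theorem says that the second contribution outweighs the first.

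Several ingredients are borrowed.
Covers of the plane branched along lines go back to Hirzebruch \cite{Hirzebruch}, and the use of positivity to constrain the way curves split in finite covers goes back to Nori \cite{Nori}.
Reading a Hodge index inequality as a bound on a second eigenvalue is familiar from the theory of Lorentzian polynomials \cite{ALOV,BrandenHuh}.
The passage from links to cohomology is Garland's \cite{Garland}, and the comparison of $\calN(S)$ with $\curv(S)$ is a quantitative form of Harer's \cite{HarerStability}, see also \cite{HatcherVogtmann}.

We close in Section \ref{Section:Thoughts} with some remarks on what the method leaves open.

\section{Periodic functions}\label{Section:Periodic}

Let a group $G$ act transitively on a set $X$, and let $f\co X\to\RR$ be invariant under a finite index subgroup $\fa$, which we may take to be normal.
The \textit{mean} of $f$ is
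\[
\EE f=\EE_X f=\frac{1}{[G:\fa]}\sum_{\gamma\,\in\, G/\fa}f(\gamma x).
\]
It depends on neither $x$ nor $\fa$.
The \textit{density} of a set is the mean of its indicator function.

\begin{lemma}\label{Lemma:Mean}
The mean is the only $G$--invariant linear functional on periodic functions that takes $1$ to $1$.
It is unchanged if $G$ is replaced by a transitive subgroup of finite index, or by a quotient through which $G$ acts.
If $q\co X\to Y$ is an equivariant map of transitive $G$--sets, then
\[
\EE_X f=\EE_Y\big(y\mapsto \EE_{q^{-1}(y)}f\big),
\]
where the inner mean is taken with respect to the stabilizer of $y$.
\end{lemma}

\begin{proof}
The average of the finitely many translates of $f$ is the constant $\EE f$, which gives uniqueness.
The two replacements of $G$ do not change the space of periodic functions, and the right side of the displayed formula is an invariant functional taking $1$ to $1$.
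So the other statements follow from uniqueness.
\end{proof}

In particular, means are preserved by pulling back along equivariant maps.
We use this without comment when we reorder a tuple of curves or forget some of its entries.

The group $\Gamma$ is transitive on the ordered $k$--simplices of $\calN(S)$ for $-1\leq k\leq g-1$, where the empty simplex has dimension $-1$.
If $\tau$ is any multicurve, we regard the components $S_1,\dots,S_v$ of $S-\tau$ as punctured surfaces.
The subgroup $\Gamma_\tau^\circ$ of $\Gamma$ that preserves each curve of $\tau$ and each of its sides has finite index in the stabilizer of $\tau$, and it acts on the curves in the $S_i$ through a surjection
\begin{equation}\label{Equation:Cut}
\Gamma_\tau^\circ\longrightarrow\Gamma(S_1)\times\cdots\times\Gamma(S_v).
\end{equation}
See Sections 1.3 and 3.6 of \cite{FarbMargalit}.

If $\tau$ is a simplex of $\calN(S)$ with $k$ vertices, then $S-\tau$ is $S_{g-k,\,n+2k}$ and the link of $\tau$ is $\calN(S-\tau)$.
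By \eqref{Equation:Cut} and Lemma \ref{Lemma:Mean}, periodic functions restrict to periodic functions on the link, and their means there may be computed with $\Gamma(S-\tau)$.
The random walk of the introduction is the operator that replaces $f(\alpha)$ by the mean of $f$ over the link of $\alpha$.

\section{Lifting braids}\label{Section:Lifting}

In this section and in Section \ref{Section:Collisions}, we treat the punctures of $S$ as marked points and let
\[
g\geq 2,\qquad b=2g+4,\qquad m=b+n.
\]
Let $\Conf$ be the space of $m$--tuples $x=(x_1,\dots,x_m)$ of distinct points of $\CC$, up to affine transformations.
It is the complement in $\PP^{m-2}$ of the hyperplanes $x_i=x_j$.
When we need an actual tuple, we may normalize so that $x_1=0$ and $x_2=1$.

A \textit{trigonal structure} over $x$ is an isomorphism class of connected three--sheeted covers $p\co R\to\PP^1$, simply branched over $x_1,\dots,x_b$ and unbranched elsewhere, together with points $y_1,\dots,y_n$ of $R$ such that $p(y_i)=x_{b+i}$.
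The surface $R$ has genus $g$ by the Riemann--Hurwitz formula.
The monodromy group of $p$ is $\Sym(3)$, so $p$ has no nontrivial deck transformations.
The trigonal structures therefore form a finite covering space $\calH\to\Conf$ that carries a family of pointed surfaces $(R,y)$.

Let $\fa$ be a finite index normal subgroup of $\Gamma$.
A \textit{level structure} on $(R,y)$ is an orientation preserving homeomorphism $h\co(R,y)\to S$ respecting the order of the marked points, taken up to isotopy and postcomposition with $\fa$.
The group $\Gamma/\fa$ permutes the level structures simply transitively, and they form a finite covering space $\calH^\fa\to\calH$.

\begin{theorem}[Hilden \cite{Hilden}, Berstein--Edmonds \cite{BersteinEdmonds}]\label{Theorem:Hilden}
Let $p\co R\to\PP^1$ be a connected, simply branched, three--sheeted cover.
Every orientation preserving homeomorphism of $R$ is isotopic to a lift of a homeomorphism of $\PP^1$ that preserves the branch set.
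\qed
\end{theorem}

\begin{lemma}\label{Lemma:Connected}
The preimage in $\calH^\fa$ of each component of $\calH$ is connected.
\end{lemma}

\begin{proof}
We must show that the monodromy of the family over each component of $\calH$ is all of $\Gamma$.
It suffices to show this after pulling back to the space of tuples in $\CC$, and so we stop dividing by affine transformations.

Suppose first that $n=0$.
A braid on $x_1,\dots,x_b$ that preserves the isomorphism class of $p$ has a unique lift to $R$.
The braid group of the plane surjects the mapping class group of the sphere with $b$ marked points, and so these lifts make up all of $\Mod(R)$, by Theorem \ref{Theorem:Hilden}.
We need to see that pure braids are enough.

Join a basepoint in $\CC$ to the $x_i$ by arcs that are otherwise disjoint, and let $t_i$ be the resulting transposition at $x_i$.
If $t_i\neq t_j$, let $\Omega$ be a disk neighborhood of the union of the $i$th and $j$th arcs.
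Its preimage is connected and has Euler characteristic one, so it is a disk.
The half twist in $\Omega$ acts on pairs of distinct transpositions by $(s,t)\mapsto(sts^{-1},s)$, an operation of order three.
The cube of the half twist thus lifts to a homeomorphism supported in the disk $p^{-1}(\Omega)$, which is trivial in $\Mod(R)$.
This cube exchanges $x_i$ and $x_j$.
Since the $t_i$ are not all equal, such exchanges generate $\Sym(b)$.
So every liftable braid can be made pure without changing its lift.

For general $n$, forgetting the $y_i$ is a fiber bundle over the space just considered.
The fiber over $p$ consists of the tuples $y$ whose images $p(y_i)$ are distinct and avoid $\infty,x_1,\dots,x_b$.
This is the complement of a divisor in the space of $n$ distinct ordered points of $R$.
It is therefore connected, and its fundamental group surjects the pure braid group of $R$.
That group surjects the kernel of $\Gamma\to\Mod(R)$, by Birman's exact sequence \cite{Birman}, and the lemma follows from the case $n=0$.
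\end{proof}

\section{The index theorem on a branched cover}\label{Section:Index}

Let $Y$ be a smooth complex projective surface, and let $B$ be a union of smooth irreducible curves $L$ with normal crossings.
Let $U=Y-B$, and let $\widetilde U\to U$ be a finite covering space, possibly disconnected.
By the Riemann existence theorem, it extends to a finite map $\phi\co Z\to Y$, where $Z$ is a disjoint union of normal projective surfaces, one for each component of $\widetilde U$.
A \textit{branch} over $L$ is an irreducible component of $\phi^{-1}(L)$.

Each point of $B$ is the center of a bidisk $\Omega$ in which $B$ is $\{z=0\}$ or $\{zw=0\}$.
Each component $\widetilde\Omega$ of $\phi^{-1}(\Omega)$ is an intermediate quotient of a cover $(s,t)\mapsto(s^N,t^N)$ of $\Omega$, see Section III.5 of \cite{BHPV}.
So $\widetilde\Omega$ has exactly one point over the center, and the preimage in $\widetilde\Omega$ of each axis is irreducible.
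This has two consequences.
Distinct branches over the same $L$ are disjoint.
And if $L$ passes through the center of $\Omega$ and $u$ lies in $\Omega\cap U$, then each point of $\phi^{-1}(u)$ determines a branch over $L$, namely the one that meets its component $\widetilde\Omega$.

Given a real function $F$ on the set of branches, we thus obtain a function $F_L$ on the fiber $\phi^{-1}(u)$ whenever $u$ is near $L$.
We write $\sum_{[L]}$ for a sum over such a fiber, with $u$ near a general point of $L$.
If $q$ is a crossing of two curves $L$ and $L'$, we write $\sum_{[q]}$ for a sum over a fiber near $q$, on which both $F_L$ and $F_{L'}$ are defined.

\begin{proposition}\label{Proposition:Index}
Suppose that, for every $L$, the function $F_L$ sums to zero on the part of the fiber that lies in any given component of $\widetilde U$.
Then
\[
\sum_L (L\cdot L)\sum\nolimits_{[L]}F_L^2\ +\ 2\sum_{q}\sum\nolimits_{[q]}F_LF_{L'}\ \leq\ 0,
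\]
where $q$ runs over the crossings of $B$.
\end{proposition}

\begin{proof}
For a branch $D$ over $L$, let $D^\sharp$ be the part of the divisor $\phi^*L$ supported on $D$.
The branches over $L$ are disjoint, so $D^\sharp$ is locally either $\phi^*L$ or zero, and is a Cartier divisor.
We have $\phi_*D^\sharp=n_DL$, where $n_D$ is the number of points of a nearby fiber that determine $D$.
The projection formula gives
\begin{equation}\label{Equation:Projection}
D^\sharp\cdot\phi^*A=n_D\,(L\cdot A)
\end{equation}
for every divisor $A$ on $Y$.
In particular, $D^\sharp\cdot D^\sharp=D^\sharp\cdot\phi^*L=n_D\,(L\cdot L)$.

Branches $D$ and $D'$ over distinct curves can meet only over a crossing $q$.
At the point of $\widetilde\Omega$ over $q$, the two divisors that pass through it have equations $z$ and $w$.
A normal surface is Cohen--Macaulay, so $\phi$ is flat, and the local intersection number is the degree of $\widetilde\Omega\to\Omega$.
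So the contribution of $q$ to $D^\sharp\cdot D'^{\,\sharp}$ is the number of points in a fiber near $q$ that determine both $D$ and $D'$.

It follows that the left side of our inequality is the self--intersection of the real Cartier divisor
\[
\mathfrak D=\sum_D F(D)\,D^\sharp.
\]
Let $A$ be ample on $Y$.
On each component of $Z$, the divisor $\phi^*A$ has positive square, and it is orthogonal to $\mathfrak D$ by \eqref{Equation:Projection} and our hypothesis.
The Hodge index theorem, applied on a resolution of that component, says that $\mathfrak D$ has nonpositive square there.
Summing over the components completes the proof.
\end{proof}

\section{Counting collisions}\label{Section:Collisions}

\begin{theorem}\label{Theorem:Main}
Let $g\geq 2$, and let $f$ be a periodic function of mean zero on the vertices of $\calN(S)$.
Let $A(f)=\EE f(\alpha)f(\beta)$, the mean over ordered edges.
Then
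\[
-\frac{1}{g-1}\,\EE f^2\leq A(f)\leq\lambda(S)\,\EE f^2.
\]
\end{theorem}

\begin{proof}
Averaging $\big(f(\alpha_1)+\cdots+f(\alpha_g)\big)^2$ over the top simplices gives $g\,\EE f^2+g(g-1)A(f)\geq 0$, which is the lower bound.

For the upper bound, choose a finite index normal subgroup $\fa$ that preserves $f$.
Let $P$ be a generic plane in $\PP^{m-2}$, and let $U=P\cap\Conf$.
By Zariski's theorem on hyperplane sections \cite{HammLe}, the map $\pi_1(U)\to\pi_1(\Conf)$ is surjective.
Let $\widetilde U$ be the restriction of $\calH^\fa$ to $U$.
Its components are the restrictions of those of $\calH^\fa$.
So, by Lemma \ref{Lemma:Connected},
\begin{equation}\label{Equation:Together}
\text{all level structures on one trigonal structure lie in one component of }\widetilde U.
\end{equation}

The hyperplane $x_i=x_j$ meets $P$ in a line $L_{ij}$.
As $P$ is generic, these lines meet only in double points $L_{ij}\cap L_{kl}$, with $i,j,k,l$ distinct, and in triple points $L_{ij}\cap L_{jk}\cap L_{ik}$.
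Let $Y$ be the blow--up of $P$ at the triple points, and keep the name $L_{ij}$ for the strict transforms.
The complement of $U$ in $Y$ has normal crossings, and two of the $L_{ij}$ now meet only if their index pairs are disjoint.
Each line contained $m-2$ triple points, and so
\begin{equation}\label{Equation:Square}
L_{ij}\cdot L_{ij}=3-m.
\end{equation}

We now define a function $F$ on branches.
Let $i<j\leq b$, and let $W\subset Y$ be the preimage of the open set where $|x_i-x_j|<|x_i-x_k|$ for all $k\neq i,j$.
It contains all of $L_{ij}$ apart from the finitely many points on exceptional curves.
Over $W\cap U$, the straight segment $I_{ij}$ from $x_i$ to $x_j$ misses the other $x_k$ and varies continuously.
For a trigonal structure $p\co R\to\PP^1$, the preimage of $I_{ij}$ contains at most one circle, which we call $c_{ij}$ when it exists.
On the part of $\widetilde U$ over $W$, consider the function
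\[
(p,y,h)\longmapsto
\begin{cases}
f\big(h(c_{ij})\big)&\text{if $c_{ij}$ exists and does not separate $R$,}\\
0&\text{otherwise.}
\end{cases}
\]
It is well defined, as $f$ is $\fa$--invariant, and it is locally constant.
Since $Z$ is normal, it extends to a locally constant function on $\phi^{-1}(W)$.
A branch over $L_{ij}$ stays connected when finitely many points are removed, so the extension takes a single value on it.
This value is $F$.
On branches over the remaining lines and over the exceptional curves, we let $F=0$.

Fix a trigonal structure and average over its level structures.
If $c_{ij}$ is nonseparating, then $F_{L_{ij}}$ has average $\EE f=0$ and its square has average $\EE f^2$.
With \eqref{Equation:Together}, this verifies the hypothesis of Proposition \ref{Proposition:Index}.
Near a double point $L_{ij}\cap L_{kl}$ with all four indices at most $b$, the product $F_{L_{ij}}F_{L_{kl}}$ vanishes unless $c_{ij}$ and $c_{kl}$ both exist and are nonseparating.
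In that case its average is $A(f)$ if $c_{ij}\cup c_{kl}$ does not separate, and is at least $-\EE f^2$ if it does, by the Cauchy--Schwarz inequality.

It remains to count.
After choosing a standard system of loops, the covers $p$ are described by the nonconstant tuples $(t_1,\dots,t_b)$ of transpositions in $\Sym(3)$ with product one.
Each cover corresponds to six tuples and has $3^n$ choices of $y$, so we may count tuples in place of trigonal structures.

\begin{claim}
The curve $c_{ij}$ exists and is nonseparating for $N_1=9(9^g-1)$ tuples.
The curves $c_{ij}$ and $c_{kl}$ exist and have nonseparating union for $N_2=27(9^{g-1}-1)$ tuples.
They exist and are nonseparating, but have separating union, for $12$ tuples.
\end{claim}

\begin{proof}[Proof of claim]
Every odd element of $\Sym(3)$ is a transposition.
So, for even $r\geq2$, there are $3^{r-1}$ tuples of $r$ transpositions with product one, and three of them are constant.

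Choose the loops so that $t_1$ and $t_2$ are the monodromies at the ends of $I_{ij}$, read in a small disk about $I_{ij}$.
The circle $c_{ij}$ exists exactly when $t_1=t_2$.
The preimage of the small disk is then a disk together with an annulus about $c_{ij}$.
So $c_{ij}$ is nonseparating exactly when the preimage of the complementary disk is connected, that is, when $(t_3,\dots,t_b)$ is not constant.
This gives $3(3^{b-3}-3)=N_1$ tuples.

Near a double point, let $t_3$ and $t_4$ belong to $I_{kl}$ in the same way, and suppose that $t_1=t_2$ and $t_3=t_4$.
By the same reasoning, the union of the circles is nonseparating exactly when $(t_5,\dots,t_b)$ is not constant, which gives $9(3^{b-5}-3)=N_2$ tuples.
If instead $t_5=\cdots=t_b=t$, then both circles are nonseparating exactly when $t_1\neq t$ and $t_3\neq t$, and this gives $3\cdot2\cdot2$ tuples.
\end{proof}

There are $\binom b2$ lines $L_{ij}$ with $i<j\leq b$, and each crosses $\binom{b-2}{2}$ others.
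After removing a common positive factor, Proposition \ref{Proposition:Index} and \eqref{Equation:Square} give
\[
(3-m)\,N_1\,\EE f^2+\binom{b-2}{2}\big(N_2\,A(f)-12\,\EE f^2\big)\leq 0.
\]
Here $m-3=2g+1+n$ and $\binom{b-2}{2}=(g+1)(2g+1)$.
Letting $\epsilon=1/(9^{g-1}-1)$, we have $N_1/N_2=3+8\epsilon/3$ and $12/N_2=4\epsilon/9$.
So $A(f)$ is at most $\EE f^2$ times
\[
\Big(1+\frac{n}{2g+1}\Big)\frac{3+8\epsilon/3}{g+1}+\frac{4\epsilon}{9}
\ \leq\ \Big(1+\frac{n}{2g}\Big)\Big(\frac{3}{g+1}+\frac{4\epsilon}{3}\Big).
\]
For $g\geq 2$ we have $4g(g+1)\leq 9(9^{g-1}-1)$, and so $4\epsilon/3\leq 3/g-3/(g+1)$.
The right side is then at most $(1+n/2g)(3/g)=\lambda(S)$.
\end{proof}

\section{From links to Laplacians}\label{Section:Garland}

A \textit{$k$--cochain} on $\calN(S)$ is an alternating periodic function on the ordered $k$--simplices, for $k\geq-1$.
We let $\langle\varphi,\psi\rangle=\EE\,\varphi\psi$, and let $d$ be the usual coboundary.
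For an ordered $(k-1)$--simplex $\tau$, the function $\varphi_\tau(\alpha)=\varphi(\alpha,\tau)$ is periodic on the link of $\tau$, and we let $\partial\varphi(\tau)$ be its mean.
By Lemma \ref{Lemma:Mean}, the adjoint of $d$ is given on $k$--cochains by $d^*=(k+1)\partial$.
Both $d$ and $d^*$ commute with $\Gamma$.
Let $\Delta=dd^*+d^*d$, and set
\[
\lambda_k=\lambda(S_{g-k,\,n+2k})=\frac{3(2g+n)}{2(g-k)^2}.
\]
The next proof is Garland's computation \cite{Garland}.

\begin{proposition}\label{Proposition:Garland}
If $0\leq k\leq g-2$ and $\varphi$ is a $k$--cochain on $\calN(S)$, then
\[
\frac{\|d\varphi\|^2}{k+2}+\frac{\|d^*\varphi\|^2}{k+1}\geq\big(1-(k+1)\lambda_k\big)\|\varphi\|^2.
\]
\end{proposition}

\begin{proof}
Expand the square of $d\varphi(\alpha_0,\dots,\alpha_{k+1})$.
The $k+2$ diagonal terms have mean $\|\varphi\|^2$.
The term indexed by $i\neq j$ is $-\varphi_\tau(\alpha_i)\varphi_\tau(\alpha_j)$, where $\tau$ is what remains after omitting $\alpha_i$ and $\alpha_j$.
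So
\[
\frac{\|d\varphi\|^2}{k+2}=\|\varphi\|^2-(k+1)\,\EE_\tau\, A(\varphi_\tau),
\]
where $A$ is computed in the link of $\tau$.
Applying Theorem \ref{Theorem:Main} to $\varphi_\tau-\partial\varphi(\tau)$ gives
\[
A(\varphi_\tau)\leq\partial\varphi(\tau)^2+\lambda_k\,\EE\varphi_\tau^2.
\]
The mean of the right side over $\tau$ is $\|d^*\varphi\|^2/(k+1)^2+\lambda_k\|\varphi\|^2$.
\end{proof}

Let
\[
r(S)=\frac{2g-n}{10}.
\]

\begin{corollary}\label{Corollary:Gap}
If $g\geq1$ and $0\leq k+1\leq r(S)$, then $\langle\Delta\varphi,\varphi\rangle\geq\|\varphi\|^2/16$ for every $k$--cochain $\varphi$ on $\calN(S)$.
\end{corollary}

\begin{proof}
When $k=-1$, the map $d$ is the inclusion of the constants, which is an isometry.
When $k\geq0$, we have $g\geq5$ and $g-k>4g/5$, and so $k\leq g-2$ and
\[
(k+1)\lambda_k\leq\frac{3(4g^2-n^2)}{20\,(4g/5)^2}\leq\frac{15}{16}.
\]
Now apply Proposition \ref{Proposition:Garland}.
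\end{proof}

\section{Separating curves}\label{Section:Separating}

Cochains on $\curv(S)$ are again alternating, periodic, and augmented.
There are now several $\Gamma$--orbits of $k$--simplices, though finitely many, and we let $\|\varphi\|^2$ be the sum of the means of $\varphi^2$ over these orbits.
By Lemma \ref{Lemma:Mean}, the norm of $d$ is bounded in terms of $S$ alone.
The $\fa$--invariant cochains compute the reduced real cohomology of $\curv^\fa$.

\begin{theorem}\label{Theorem:Uniform}
There is a constant $C=C(S)$ such that, for every finite index $\fa$ and every $k$ with $0\leq k\leq r(S)-1$, each $\fa$--invariant $k$--cocycle $\varphi$ on $\curv(S)$ equals $d\psi$ for an $\fa$--invariant $\psi$ with $\|\psi\|\leq C\|\varphi\|$.
\end{theorem}

For a multicurve $\sigma$, let $\sigma^\flat$ consist of those curves of $\sigma$ that have different components of $S-\sigma$ on their two sides.
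So $\sigma^\flat$ is empty exactly when $\sigma$ lies in $\calN(S)$.
Deleting a curve of $\sigma-\sigma^\flat$ leaves $\sigma^\flat$ unchanged, and deleting a curve of $\sigma^\flat$ makes $\sigma^\flat$ strictly smaller.

Suppose that $\tau^\flat=\tau$, and let $S_1,\dots,S_v$ be the components of $S-\tau$.
The multicurves $\sigma$ with $\sigma^\flat=\tau$ are the unions of $\tau$ with the simplices, possibly empty, of the join
\[
J_\tau=\calN(S_1)*\cdots*\calN(S_v).
\]
Every finite index subgroup of $\prod\Gamma(S_i)$ contains a product of finite index normal subgroups.
So the complex of periodic cochains on $J_\tau$, graded by the number of curves in a simplex, is the tensor product of those of the $\calN(S_i)$.
We give it the tensor product inner product.

\begin{lemma}\label{Lemma:Join}
Let $g\geq 1$, let $\tau=\tau^\flat$ have $e$ curves, and let $\chi$ be a periodic cocycle on the simplices of $J_\tau$ with $s$ curves.
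If $e+s\leq r(S)$, then $\chi$ has a unique periodic primitive of least norm, and this norm is at most $4\|\chi\|$.
\end{lemma}

\noindent
When $s=0$, this means that $\chi=0$.

\begin{proof}
The genera of the $S_i$ add up to $g-e+v-1$, and their numbers of punctures add up to $n+2e$.
So
\[
\sum r(S_i)\geq r(S)-\frac{4e}{10}\geq s.
\]
Whenever $s=s_1+\cdots+s_v$ with all $s_i\geq0$, there is thus an $i$ with $s_i\leq r(S_i)$.
This $S_i$ has positive genus, since it either equals $S$ or has a puncture.
The Laplacian of a tensor product is the sum of the Laplacians of the factors, each of which is nonnegative.
By Corollary \ref{Corollary:Gap}, we have $\Delta\geq1/16$ in the degree of $\chi$.

The cochains invariant under a suitable product of finite index normal subgroups form a finite dimensional space that contains $\chi$ and is preserved by $d$ and $d^*$.
In this space we may solve $\Delta\omega=\chi$.
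Then $d^*d\omega=\chi-dd^*\omega$ is a cocycle orthogonal to all cocycles, and so it vanishes.
Thus $d^*\omega$ is a primitive of $\chi$.
It is orthogonal to all periodic cocycles, so it is the unique primitive of least norm, and $\|d^*\omega\|^2=\langle\chi,\omega\rangle\leq16\|\chi\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem:Uniform}]
Let $\calF^e$ be the space of $\fa$--invariant cochains that vanish on every $\sigma$ with $|\sigma^\flat|<e$.
It is preserved by $d$.
Every $\fa$--invariant $k$--cochain lies in $\calF^0$, and none but zero lies in $\calF^{k+2}$.
Since $d$ is bounded, it suffices to show that each $k$--cocycle $\varphi$ in $\calF^e$ admits an $\fa$--invariant $\psi$ such that $\varphi-d\psi$ lies in $\calF^{e+1}$ and $\|\psi\|\leq C'\|\varphi\|$, with $C'$ depending only on $S$.

For an ordered multicurve $\tau=\tau^\flat$ with $e$ curves, let $\varphi_\tau(\eta)=\varphi(\eta,\tau)$.
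This is a periodic cochain on $J_\tau$, by \eqref{Equation:Cut}.
As $\varphi$ lies in $\calF^e$, the terms of $d\varphi(\eta,\tau)$ that omit a curve of $\tau$ vanish, and so $\varphi_\tau$ is a cocycle.
Let $\psi_\tau$ be its primitive of least norm, given by Lemma \ref{Lemma:Join}.
Set $\psi(\eta,\tau)=\psi_\tau(\eta)$, and let $\psi$ vanish on the simplices with $|\sigma^\flat|\neq e$.
Uniqueness of the $\psi_\tau$ shows that $\psi$ is a well defined $\fa$--invariant cochain.
It lies in $\calF^e$, and $d\psi(\eta,\tau)=d\psi_\tau(\eta)=\varphi(\eta,\tau)$.
So $\varphi-d\psi$ lies in $\calF^{e+1}$.

To estimate the norm, choose one $\tau$ from each $\Gamma$--orbit.
For each of these, and each possible vector $(s_1,\dots,s_v)$, choose one simplex $\eta$ of $J_\tau$ with $s_i$ curves in $S_i$.
The group $\Gamma_\tau^\circ$ is transitive on the simplices with a given vector.
Averaging first over $\Gamma_\tau^\circ$ and then over $\Gamma$, we find that every cochain $\xi$ satisfies
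\[
\sum_\tau\ \EE_{\tau'\in\,\Gamma\tau}\,\|\xi_{\tau'}\|^2=\sum_{(\eta,\tau)}\EE_{\Gamma(\eta,\tau)}\,\xi^2,
\]
where the sums run over our choices of the appropriate dimension.
The finite list of simplices $(\eta,\tau)$ depends only on $S$, and it meets every orbit of simplices with $|\sigma^\flat|=e$.
So this quantity is at least $\|\psi\|^2$ when $\xi=\psi$, and is at most a fixed multiple of $\|\varphi\|^2$ when $\xi=\varphi$.
Since $\|\psi_\tau\|\leq4\|\varphi_\tau\|$ for every $\tau$, the proof is complete.
\end{proof}

\section{Generating finite index subgroups}\label{Section:Groups}

The next statement contains the corollary of the introduction, as $3/g+1/(g-1)<4/(g-1)$.

\begin{corollary}\label{Corollary:Dense}
Let $g\geq2$, let $\fa$ have finite index in $\Gamma$, and let $X$ be an $\fa$--invariant set of vertices of $\calN(S)$ with density $\mu>\lambda(S)+1/(g-1)$.
Then the graph spanned by $X$ has a component whose stabilizer in $\fa$ lies in no proper finite index subgroup of $\fa$.
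\end{corollary}

\begin{proof}
For a nonempty periodic set of vertices $T$, let $\rho(T)=A(1_T)/\EE1_T$.
The lower bound of Theorem \ref{Theorem:Main}, applied to $1_X-\mu$, gives
\[
\rho(X)\geq\mu-\frac{1-\mu}{g-1}>\lambda(S).
\]
The set $X$ is a finite union of $\fa$--orbits of components, with no edges between different orbits, and $\rho(X)$ is a weighted average of their ratios.
So there is a component $X_0$ with $\rho(\fa X_0)>\lambda(S)$.

Suppose that the stabilizer of $X_0$ lies in a proper finite index subgroup $\fb$ of $\fa$.
Then $\fa X_0$ is the disjoint union of the sets $a\fb X_0$, for $a$ in $\fa/\fb$, and no edge joins two of them.
They are translates of one another, so each has ratio $\rho(\fa X_0)$.
The difference $f$ of two of their indicator functions has mean zero and satisfies $A(f)=\rho(\fa X_0)\,\EE f^2$.
This contradicts Theorem \ref{Theorem:Main}.
\end{proof}

Let $\fa_\circ$ be the normal subgroup of $\fa$ generated by the elements that fix a nonseparating curve.
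If $\fa$ acts trivially on $\mathrm H_1(S;\FF_3)$ and $g\geq2$, then $\pi_1(\curv^\fa)$ is the quotient of $\fa$ by the subgroup generated by its reducible elements, see Section 7 of \cite{Kent}.
So it is a quotient of $\fa/\fa_\circ$.
The argument below is that of \cite{BallmannSwiatkowski,Zuk}.

\begin{corollary}
If $3(2g+n)<(g-1)^2$ and $g\geq 2$, then $\fa/\fa_\circ$ has property (T) for every finite index $\fa$.
So does $\pi_1(\curv^\fa)$ when $\fa$ acts trivially on $\mathrm H_1(S;\FF_3)$.
\end{corollary}

\begin{proof}
By the Delorme--Guichardet theorem, it suffices to find a fixed point for each affine isometric action of $\fa/\fa_\circ$ on a real Hilbert space $V$.

Consider the alternating $V$--valued functions on ordered simplices of $\calN(S)$ that are equivariant for the linear part of the action.
Their pointwise inner products are $\fa$--invariant, so they form Hilbert spaces under $\EE$.
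The stabilizer in $\fa$ of a vertex acts trivially on $V$.
So the restriction of such a cochain to the link of a vertex takes finitely many values and has periodic coordinates.
The proof of Proposition \ref{Proposition:Garland} therefore applies with $k=1$.
Our hypothesis says that $2\lambda_1<1$, and so $\Delta$ is invertible on $1$--cochains.
As in Lemma \ref{Lemma:Join}, every $1$--cocycle is then a coboundary.

Since vertex stabilizers act trivially, there is a map $u$ from the vertices to $V$ that is equivariant for the affine action.
Then $du$ is a $1$--cocycle, and $du=dw$ for some $w$ that is equivariant for the linear action.
As $\calN(S)$ is connected \cite{HarerStability}, the map $u-w$ is constant, and its value is a fixed point.
\end{proof}

\section{Thoughts on what remains}\label{Section:Thoughts}

We do not know the true order of the second eigenvalue.
For functions of the mod $2$ homology class of a curve in a closed surface, the nontrivial eigenvalues are $(-1\pm2^{g-1})/(2^{2g-1}-2)$.
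It would be interesting to know whether an exponentially small bound holds for all finite index subgroups, and whether Theorem \ref{Theorem:Uniform} holds in the whole of Boggi's range.

Our inequalities have real coefficients, and they say nothing about whether $\pi_1(\curv^\kappa)$ has finite quotients that survive at every congruence level.
That is the question that matters for the congruence kernel, and we end with a test case for it.

Let $S$ be closed of large genus.
Dunfield and Thurston \cite{DunfieldThurston} show that $\Gamma$ acts as the full alternating group on each orbit of kernels of surjections from $\pi_1(S)$ to a fixed nonabelian finite simple group.
Take two such orbits $X$ and $X'$ of different sizes.
Since $\mathrm H^2(\Gamma;\FF_2)\cong\FF_2$, the action on one of $X$, $X'$, and $X\sqcup X'$ lifts to the double cover of the alternating group on that set.
The kernel of the lift has index two in a congruence subgroup.
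We do not know whether it is congruence.

\end{document}
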